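\documentclass{article}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Hs}{\mathcal H^s}
\newcommand{\Ss}{\mathcal S_*}
\newcommand{\uP}{u^{\mathrm P}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sC}{\mathsf C}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\st}{\mathsf t}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Ill-posedness above the scaling exponent for a quasilinear wave equation satisfying the null condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}

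\emph{The counterexamples showing that the Smith--Tataru theorem is sharp rely on the steepening of a plane wave, which Tataru's nonlinear null condition rules out. We prove that this condition nevertheless does not give well-posedness down to the scaling exponent. We exhibit a scalar quasilinear wave equation in three space dimensions which satisfies the nonlinear null condition, has scaling exponent $5/2$, and is ill-posed in $H^s\times H^{s-1}$ for $5/2<s<(5+\sqrt{33})/4=2.686\ldots$ We obtain norm inflation, and small compactly supported data with no solution in this space on any time interval.}

\section{Introduction}

We are interested in the least regularity at which one can solve
\begin{equation}\label{QLW}
g^{\alpha\beta}(\p u)\,\p_\alpha\p_\beta u=0,\qquad (u,\p_tu)_{|t=0}=(u_0,u_1)\in H^s(\R^n)\times H^{s-1}(\R^n),
\end{equation}
where $g$ is a smooth Lorentzian metric and $g(0)$ is the Minkowski metric. The symmetry $u\mapsto\lambda^{-1}u(\lambda\,\cdot)$ singles out the scaling exponent $s_c=\frac n2+1$. Energy estimates give local well-posedness for $s>s_c+1$. Strichartz estimates were used to lower this bound in \cite{BC,T1,KR}, and these efforts led to the following result.

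\begin{theorem}[Smith--Tataru \cite{ST}]
The problem \eqref{QLW} is locally well-posed for $s>11/4$ if $n=2$, and for $s>3$ if $n=3$.
\end{theorem}

For general equations these exponents cannot be lowered. This is due to Lindblad \cite{L} for $n=3$ and to Ohlmann \cite{O} for $n=2$. Both treat the equation $\Box u=(Du)D^2u$ with $D=\p_1-\p_t$. An, Chen and Yin \cite{ACY} obtained related results for fluids. In all these examples a wave changes its own speed of propagation, and its characteristics concentrate.

This mechanism is absent when the equation satisfies the \emph{nonlinear null condition} of Tataru \cite{T2}:
\begin{equation}\label{null}
\frac{\p g^{\alpha\beta}(p)}{\p p_\gamma}\,\xi_\alpha\xi_\beta\xi_\gamma=0\qquad\text{whenever}\qquad g^{\alpha\beta}(p)\xi_\alpha\xi_\beta=0 .
\end{equation}
Tataru conjectured that \eqref{null} lowers the threshold. Ai, Ifrim and Tataru \cite{AIT} confirmed this for the time-like minimal surface equation, reaching $s>s_c+\frac14$ for $n\ge3$. For the same equation with $n=3$, Moschidis and Rodnianski \cite{MR} reached $s>s_c+\frac16$. For \emph{semilinear} equations with null forms in three dimensions, Klainerman and Machedon \cite{KM} proved well-posedness for every $s$ above scaling.

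It is therefore natural to ask whether \eqref{null} gives well-posedness for all $s>s_c$. To our knowledge, no obstruction above scaling was known under \eqref{null}. We show that the answer is negative.

Our model equation, posed on $\R^{1+3}$, is
\begin{equation}\label{model}
\mathcal L(u):=\p_t^2u-\Delta u+\{u,\p_tu\}=0,\qquad \{f,h\}=\p_1f\,\p_2h-\p_2f\,\p_1h .
\end{equation}
It has the form \eqref{QLW}, with
\[
g^{\alpha\beta}(p)\xi_\alpha\xi_\beta=\xi_0^2-\xi_1^2-\xi_2^2-\xi_3^2+\xi_0(p_1\xi_2-p_2\xi_1).
\]
This form is Lorentzian for every $p$. The left side of \eqref{null} equals $\xi_0(\xi_1\xi_2-\xi_2\xi_1)=0$, so the null condition holds. We set
\[
s_*=\frac{5+\sqrt{33}}4=2.686\ldots,\qquad \|u[t]\|_{\Hs}=\|u(t)\|_{H^s}+\|\p_tu(t)\|_{H^{s-1}} .
\]
A \emph{solution in $\Hs$} on $[0,T]$ is a distributional solution with $(u,\p_tu)\in L^\infty([0,T];H^s\times H^{s-1})$. For $s>5/2$, the pair $u[t]=(u,\p_tu)(t)$ is then weakly continuous in $t$.

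\begin{theorem}[Norm inflation]\label{main1}
Let $5/2<s<s_*$ and $0<\varepsilon<1$. There exist $u_0,u_1\in C_c^\infty(B(0,\varepsilon))$ with $\|(u_0,u_1)\|_{\Hs}\le\varepsilon$ such that \eqref{model} has no solution on $[0,\varepsilon]$ with these data and with $\sup_{t}\|u[t]\|_{\Hs}\le1/\varepsilon$.
\end{theorem}

\begin{theorem}[Non-existence]\label{main2}
Let $5/2<s<s_*$. There exist compactly supported data, smooth away from the origin and arbitrarily small in $\Hs$, for which \eqref{model} has no solution in $\Hs$ on $[0,T]$, for any $T>0$.
\end{theorem}

Thus the result of \cite{KM} has no quasilinear analogue. Moreover $s_*>s_c+\frac16$, so the exponent of \cite{MR} cannot be extended to all equations satisfying \eqref{null}.

\begin{remark}
We do not claim that $s_*$ is optimal. In Theorem \ref{main1} we do not decide whether the smooth solution breaks down or only becomes large. Minimal surfaces have a stronger null structure than \eqref{model}, and our results do not apply to them.
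\end{remark}

The proof borrows several ideas. Trapping a wave near a ray by a rough metric goes back to the linear counterexamples of Smith--Sogge \cite{SS} and Smith--Tataru \cite{ST2}. There the metric is prescribed, whereas here the solution has to create it. Periodic systems of lenses \cite{KL} and quasi-phase-matching \cite{ABDP} come from optics. Our stability estimate combines a relative energy argument in the spirit of \cite{D} with Alinhac's ghost weight \cite{A}.

\subsection*{Notations}

We write $x=(x_1,y)$ with $y=(x_2,x_3)$, and $\nabla'=\nabla_y$, $\p=(\p_t,\nabla)$, $\Box=\p_t^2-\Delta$. We put $\sigma=s-1$, so that
\[
3/2<\sigma<(1+\sqrt{33})/4<17/10 .
\]
The symbol $o(1)$ refers to the limit $\lambda\to\infty$, all other choices being fixed. A quantity is \emph{negligible} if it is $O(\lambda^{-k})$ for every $k$. Implicit constants never depend on $\lambda$.

Profiles are functions of $(X,Y)\in\R\times\R^2$. The variable dual to $X$ is $k$, and the \emph{spectrum} of a profile is the support in $k$ of its Fourier transform. We write $\|F\|_{\dot H^\sigma_X}=\||\p_X|^\sigma F\|_{L^2}$. The space $\Ss$ consists of the real Schwartz functions whose spectrum is a compact subset of $\R\setminus\{0\}$. A subset of $\Ss$ is \emph{bounded} if it is bounded in the Schwartz space and all its spectra lie in one such compact set. The operators
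\[
\sD_\tau=\exp\big(-\tfrac\tau2\p_X^{-1}\Delta_Y\big),\qquad (\sT_\Phi F)(X,Y)=F(X-\Phi(Y),Y)
\]
are unitary on $L^2$ and commute with $\p_X$. At frequency $k$ they act as $e^{i\tau\Delta_Y/2k}$ and $e^{-ik\Phi}$. They preserve $\Ss$ when $\Phi$ is a polynomial.

\section{Strategy and choice of the parameters}

The solution is made of a thin \emph{pulse} moving along the $x_1$ axis and of many short waves, the \emph{lenses}, moving along the $x_3$ axis. Each lens is focused at the moment when the pulse crosses it. It delays the pulse by an amount which depends on $y$, and which we can prescribe.

A free pulse would spread before its weak self-interaction had any effect. The lenses refocus it many times. They are also arranged so that the small nonlinear effects add up, and compress part of the pulse to a much higher frequency.

\subsection{The equation for a thin pulse}

Given constants $c_1,c_2>0$ and a large frequency $\lambda$, we set
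\begin{equation}\label{par}
\kappa=c_1\lambda^{3/2-\sigma},\qquad \ell=c_2\kappa,\qquad\theta=(\lambda\ell)^{-1/2},\qquad\delta=(\lambda\theta)^{-1},\qquad\mathcal N=2c_1\lambda^{-\sigma}.
\end{equation}
The pulse has thickness $\lambda^{-1}$ and width $\delta$. It spreads in time $\ell=\lambda\delta^2=\delta/\theta$, and $\kappa$ is the size of the nonlinear effect during that time. The three quantities
\begin{equation}\label{cond}
\kappa\sim\lambda^{3/2-\sigma},\qquad \kappa^{-1}\theta^{1/2}\sim\lambda^{(10\sigma-17)/8},\qquad \kappa^{-1}\theta\,\delta^{3-2\sigma}\sim\lambda^{\sigma^2-\sigma/2-2}
\end{equation}
are negative powers of $\lambda$. The last one measures the total size of the lenses, and it is the source of the exponent $s_*$.

Let $W(\tau)\in\Ss$, and consider
\begin{equation}\label{pulse}
\uP=2\kappa\theta\lambda^{-1}(\p_X^{-1}W)(\tau,X,Y),\qquad X=\lambda(x_1-t-b),\quad Y=y/\delta,\quad\tau=t/\ell+\text{const}.
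\end{equation}
Then $\p_1\uP=2\kappa\theta W$ and $\|\p_1\uP\|_{L^2(dx)}=\mathcal N\|W\|_{L^2}$. Since $\p_t=-\lambda(\p_X-\theta^2\p_\tau)$, substitution gives
\begin{equation}\label{parax}
\mathcal L(\uP)=-\frac{4\kappa\theta}{\ell}\Big(W_\tau+\tfrac12\p_X^{-1}\Delta_YW-\kappa\,q(W,W)+O(\theta^2)\Big),
\end{equation}
where
\[
q(F,F')=(\p_X^{-1}\p_{Y_1}F)\,\p_XF'-F\,\p_{Y_1}F'.
\]
The remainder in \eqref{parax} is $O(\theta^2)$ in the Schwartz space if $W,W_\tau,W_{\tau\tau}$ stay in a bounded subset of $\Ss$.

\subsection{Reduction to two propositions}

\begin{definition}
Let $T_1>0$, let $\mathcal F$ be a finite set of real polynomials in $Y$, and let $\mathcal K\subset\Ss$ be bounded. A \emph{guided profile} consists of an integer $N\le T_1/\kappa$, polynomials $\Phi_1,\dots,\Phi_{N-1}\in\mathcal F$, and a function $W$ on $[0,N]$. We require that $W$ be $C^2$ on each interval $(n,n+1)$, with $W,W_\tau,W_{\tau\tau}\in\mathcal K$. Its \emph{defect} and its \emph{size} are
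\begin{align*}
\mathcal D&=\int_0^N\big\|W_\tau+\tfrac12\p_X^{-1}\Delta_YW-\kappa q(W,W)\big\|_{L^2}\,d\tau+\sum_{n=1}^{N-1}\|W(n^+)-\sT_{\Phi_n}W(n^-)\|_{L^2},\\
\mathcal G&=\max_n\Big(\sup_{n<\tau<n+1}\|\p_{Y_1}W\|_{L^\infty}+\Big\|\sup_{n<\tau<n+1,\ Y}|\p_XW|\Big\|_{L^2_X}\Big).
\end{align*}
\end{definition}

The first proposition says that solutions of \eqref{model} follow guided profiles.

\begin{proposition}\label{transfer}
There is an absolute constant $C_0$ with the following property. Fix $T_1,\mathcal F,\mathcal K,c_1,c_2,M,k_0$, with $6c_2T_1\le1$, and let a guided profile be given for each large $\lambda$. Then there are a time $t_*\le2c_2T_1$ and data in $C_c^\infty(B(0,6c_2T_1))$ with
\[
\|(u_0,u_1)\|_{\Hs}\le4c_1\|W(0^+)\|_{\dot H^\sigma_X}+o(1),
\]
such that every solution with these data and with $\sup_{[0,t_*]}\|u[t]\|_{\Hs}\le M$ satisfies
\[
\|u[t_*]\|_{\Hs}\ge2c_1k_0^\sigma\Big(\|\one_{|k|\ge k_0}W(N^-)\|_{L^2}-C_0e^{C_0T_1(1+\mathcal G^2)}\mathcal D\Big)-o(1).
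\]
\end{proposition}

The second one provides profiles which grow.

\begin{proposition}\label{growth}
For every $R>1$ there are $T_1,\mathcal F,\mathcal K,k_0$ and $\mathsf m>0$ such that, for all small $\kappa$, some guided profile satisfies $\|W(0^+)\|_{\dot H^\sigma_X}\le\mathsf m$ and
\[
k_0^\sigma\Big(\|\one_{|k|\ge k_0}W(N^-)\|_{L^2}-C_0e^{C_0T_1(1+\mathcal G^2)}\mathcal D\Big)\ge R\,\mathsf m .
\]
\end{proposition}

Proposition \ref{transfer} is proved in Sections \ref{secE}--\ref{secT}, and Proposition \ref{growth} in Section \ref{secG}. The theorems are deduced in Section \ref{secF}.

\section{A weighted energy estimate and related lemmas}\label{secE}

In this section we compare a solution $u$ with a smooth function $u^a$, using only the $\Hs$ bound on $u$. The difference $w=u-u^a$ solves
\[
\Box w+\{u,w_t\}+\{w,u^a_t\}=-\mathcal L(u^a).
\]
Let $e=\frac12|\p w|^2$, and let $G$ be a bounded $C^1$ function of $x_1-t$ with bounded derivative. We multiply by $Gw_t$ and use $\int f\{g,h\}=\int h\{f,g\}$. This gives
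\begin{multline}\label{identity}
\frac d{dt}\int Ge+\frac12\int G'\big((w_t+\p_1w)^2+|\nabla'w|^2\big)\\
=-\frac12\int G'\,\p_2u\,w_t^2-\int Gw_t\{w,u_t^a\}-\int Gw_t\,\mathcal L(u^a).
\end{multline}
The computation is legitimate for solutions in $\Hs$, since $\p u\in L^\infty$ and $\p^2u\in L^\infty_tL^2_x$. No second derivative of $u$ appears in \eqref{identity}. The next lemma controls the only cubic term in $w$.

\begin{lemma}\label{cubic}
Let $\gamma(x_1)$ be positive and bounded, with $\gamma(r+h)\le A\langle\lambda h\rangle^2\gamma(r)$ for all $r,h$. If $\lambda^\sigma\|\p_1f\|_{L^2}+\|\p_1f\|_{H^\sigma}\le A$, then
\[
\int\gamma\,(\p_1f)^4\,dx\le C_A\,\lambda^{3-2\sigma}\int\gamma\,|\nabla'f|^2dx .
\]
\end{lemma}

\begin{proof}
We take a Littlewood--Paley decomposition in $x_1$ only, $f=\sum f_\mu$ with $\mu=2^j\lambda$ and $j\ge0$. The piece $f_\lambda$ contains all the low frequencies. By Bernstein's inequality,
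\[
\sup_{x_1}\|\p_1f_\mu\|_{L^2_y}^2\lesssim\mu\|\p_1f_\mu\|_{L^2}^2\lesssim\mu^{1-2\sigma}.
\]
The function $\p_1f_\mu$ is the convolution of $\mu f$ with a Schwartz kernel at scale $\mu^{-1}\le\lambda^{-1}$. The assumption on $\gamma$ therefore gives $\int\gamma|\nabla'\p_1f_\mu|^2\lesssim\mu^2\int\gamma|\nabla'f|^2$. In each plane $x_1=\text{const}$ we apply Ladyzhenskaya's inequality $\|h\|_{L^4_y}^4\lesssim\|h\|_{L^2_y}^2\|\nabla'h\|_{L^2_y}^2$, and we obtain
\[
\int\gamma\,(\p_1f_\mu)^4\lesssim\mu^{3-2\sigma}\int\gamma|\nabla'f|^2.
\]
Since $\sigma>3/2$, we can sum in $L^4(\gamma\,dx)$.
\end{proof}

\begin{lemma}\label{energy}
Let $u^a=v+\uP$, and suppose that $\lambda^\sigma\|\p w\|_{L^2}+\|\p w\|_{H^\sigma}\le A$ on $I=[t',t'']$. Let $\gamma$ be continuous, as in Lemma \ref{cubic}, with $\int\gamma\le1$, and evaluate it at $x_1-t-b$. For $\lambda\ge\lambda_0(A)$,
\[
\|\p w(t'')\|_{L^2}\le e^{C\Gamma}\Big(\|\p w(t')\|_{L^2}+\int_I\|\mathcal L(u^a)\|_{L^2}dt\Big),
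\]
where $C$ is an absolute constant and
\[
\Gamma=\int_\R\gamma+\int_I\Big(\|\p^2v\|_{L^\infty}+\|\p_t\p_2\uP\|_{L^\infty}+\|\gamma\,\p_2u^a\|_{L^\infty}+\|\gamma^{-1}(\p_t\p_1\uP)^2\|_{L^\infty}\Big)dt .
\]
\end{lemma}

\begin{proof}
We use \eqref{identity} with $G'=\gamma$ and $G(-\infty)=1$, so that $1\le G\le1+\int\gamma$. Write $\p_2u=\p_2u^a+\p_2w$. We have
\[
\tfrac12\gamma|\p_2w|w_t^2\le\tfrac18\gamma|\nabla'w|^2+4\gamma(\p_1w)^4+4\gamma(w_t+\p_1w)^4 .
\]
By interpolation, $\|\p w\|_{L^\infty}\lesssim A\lambda^{3/2-\sigma}=o(1)$. Together with Lemma \ref{cubic}, this shows that the last two terms are absorbed by the left side of \eqref{identity}. Next,
\[
G\,|w_t\,\p_2w\,\p_t\p_1\uP|\le\tfrac18\gamma|\nabla'w|^2+8\gamma^{-1}(\p_t\p_1\uP)^2w_t^2 .
\]
The remaining quadratic terms are bounded by $Ce$ times the integrand of $\Gamma$. Gronwall's inequality concludes the proof.
\end{proof}

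\section{Construction of the lenses and control of their norm}\label{secL}

\subsection{One lens}

Fix a nonzero $\alpha\in C_c^\infty(\R^3\setminus0)$ which is invariant under rotations about the $\xi_3$ axis and is supported where $|\xi/|\xi|-e_3|\le1/100$. Let
\[
\psi(t,x)=\operatorname{Re}\int e^{i(x\cdot\xi-t|\xi|)}\alpha(\xi)\,d\xi .
\]
This free wave is radial in $(x_1,x_2)$, hence $\{\psi,\psi_t\}=0$. \emph{All its multiples, translates and dilates are therefore exact solutions of \eqref{model}.}

Let $\mathcal C=\{r(1,\omega):r\in\R,\ |\omega|=1,\ |\omega-e_3|\le1/10\}$. For all $j$ and $k$,
\begin{equation}\label{decay}
\|\p^j\psi(t)\|_{L^2}\lesssim1,\qquad\|\p^j\psi(t)\|_{L^\infty}\lesssim\langle t\rangle^{-1},\qquad|\p^j\psi(t,x)|\lesssim\langle\operatorname{dist}((t,x),\mathcal C)\rangle^{-k}.
\end{equation}
The first two bounds are the usual energy and dispersive estimates. For the third, $\psi$ decays rapidly in $|t|-|x|$: inside the light cone by integration by parts in $|\xi|$, and outside by finite speed of propagation. By non-stationary phase, it also decays rapidly in $|(t,x)|$ outside any conic neighbourhood of the lines $\R(1,\xi/|\xi|)$, $\xi\in\operatorname{supp}\alpha$.

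For a function $F$ on $\R^{1+3}$, let $\widetilde F(t,y)=F(t,t,y)$. The map $\xi\mapsto(\xi_1-|\xi|,\xi_2,\xi_3)$ is a diffeomorphism near $\operatorname{supp}\alpha$, and its first component is negative there. Hence the restrictions $\widetilde{\p^j\psi}$ are Schwartz functions whose time frequencies stay away from $0$. There is thus a Schwartz function $\varphi(t,y)$ with
\[
2\p_t\varphi=-\widetilde{\p_2\psi},
\]
and $\varphi\ne0$. We define
\[
\mathcal E[\varphi,\psi]=\tfrac12\Big((\p_t\varphi)^2+|\nabla'\varphi|^2-\p_2\big(\varphi\,\widetilde{\p_1\psi}\big)\Big),\qquad\Phi_0(y)=\int_\R\mathcal E[\varphi,\psi]\,dt .
\]
The function $\Phi_0$ will be the net shift that one lens produces in the pulse. It is a Schwartz function, and $\int\Phi_0>0$. Its translates are enough to produce any polynomial shift.

\begin{lemma}\label{jets}
Let $m\ge1$, and let $\mathcal J$ be the space of polynomials of degree at most $m$ on $\R^2$, modulo constants. There are points $y_1,\dots,y_{i_0}$ such that every element of $\mathcal J$ is the Taylor polynomial at $0$ of a function $\sum_i\beta_i\Phi_0(\cdot-y_i)$ with $\beta_i\ge0$. The $\beta_i$ can be chosen bounded on bounded subsets of $\mathcal J$.
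\end{lemma}

\begin{proof}
Suppose that the convex cone generated by the Taylor polynomials of all translates of $\Phi_0$ is not $\mathcal J$. Then it lies in a closed half-space. This gives a nonzero operator $P(\p)$, with constant coefficients and no term of order zero, such that $P(\p)\Phi_0\ge0$ everywhere. This function has integral zero, so it vanishes. Taking Fourier transforms gives $\Phi_0=0$, which is false.

So the cone is all of $\mathcal J$. It remains to represent the elements of a basis and their opposites, which uses finitely many translates.
\end{proof}

\subsection{The sequence of lenses}

Let $d\ge2$ bound the degrees in $\mathcal F$. We introduce
\[
L=\lambda^\nu,\qquad\rho=L\delta,\qquad B=(\theta L^{d-1})^{1/2},\qquad\text{so that }\ \lambda\rho B^2=L^d .
\]
The lenses will have size $\rho$ and amplitude $B$. By \eqref{cond}, we can fix $\nu>0$ so small that
\begin{equation}\label{cond2}
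L^{10d}B=o(\kappa),\qquad\kappa^{-1}B^2\rho^{3-2\sigma}=o(1).
\end{equation}
Then we fix $m\ge d$ with $L^{d-m-1}\le\lambda^{-1}$. The polynomials $L^{-d}\Phi_n(L\,\cdot)$ are bounded uniformly in $\lambda$. Lemma \ref{jets} and Taylor's formula give bounded numbers $\beta_{n,i}\ge0$ and numbers $b_n$, with $b_0=0$ and $|b_n-b_{n-1}|\lesssim B^2\rho$, such that
\begin{equation}\label{taylor}
L^d\sum_i\beta_{n,i}\Phi_0(Y/L-y_i)=\lambda(b_n-b_{n-1})+\Phi_n(Y)+O(\lambda^{-1}|Y|^{m+1}).
\end{equation}

Let $\Delta_0=2i_0L\rho$, which is $o(\ell)$, and let $t_n=n(\ell+\Delta_0)$. We divide time into \emph{free intervals} $I_n=[t_n,t_n+\ell]$, $0\le n<N$, and \emph{windows} $I_n'=[t_n-\Delta_0,t_n]$, $1\le n<N$. The final time is $t_*=t_{N-1}+\ell\le2c_2T_1$. We place $i_0$ lenses in each window, at the points
\[
z_{n,i}=(t_{n,i},\,t_{n,i}+b_{n-1},\,\rho y_i),\qquad t_{n,i}=t_n-\Delta_0+(2i-1)L\rho ,
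\]
and we set
\[
v_n=B\rho\sum_i\sqrt{\beta_{n,i}}\;\psi\Big(\frac{(t,x)-z_{n,i}}\rho\Big),\qquad v=\sum_nv_n .
\]

\begin{lemma}\label{guide}
On $[0,t_*]$ the following hold.
\begin{itemize}
\item[(i)] $\|\mathcal L(v)\|_{L^2}$ is negligible.
\item[(ii)] $\|v[t]\|_{\Hs}=o(1)$, $\|\p v\|_{L^\infty}\lesssim B$, and $\int_0^{t_*}\|\p^2v\|_{L^\infty}dt=o(1)$.
\item[(iii)] For $t\in I_n$, the function $v$ is negligible on $|x_1-t-b_n|\le\rho$. For $t\in I_n'$, the function $v-v_n$ is negligible on $|x_1-t-b_{n-1}|\le\rho$. The same holds for their derivatives.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that the cones $z_{n,i}+\mathcal C$ are at mutual distances $\gtrsim L\rho$. Two vertices differ by $\tau(1,e_1)+o(|\tau|)$, where $|\tau|\ge2L\rho$. Given two directions $\omega,\omega'$ of $\mathcal C$, consider the linear form
\[
(t,x)\mapsto t-\frac{x\cdot(\omega+\omega')}{1+\omega\cdot\omega'} .
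\]
It has norm at most $2$, vanishes at $(1,\omega)$ and $(1,\omega')$, and is at least $1/2$ at $(1,e_1)$. This proves the claim.

By \eqref{decay}, the product of two different lenses, or of their derivatives, is negligible. Each lens solves \eqref{model}, so (i) follows. We also get $\|\p v\|_{L^\infty}\lesssim B$, and
\[
\|v\|_{H^j}^2+\|\p_tv\|_{H^{j-1}}^2\lesssim NB^2\rho^{5-2j},\qquad j=2,3.
\]
By interpolation and \eqref{cond2}, $\|v[t]\|_{\Hs}^2\lesssim\kappa^{-1}B^2\rho^{3-2\sigma}=o(1)$. The dispersive bound in \eqref{decay} gives $\int\|\p^2v\|_{L^\infty}dt\lesssim NB\log\lambda=o(1)$. This proves (ii).

For (iii), let $(t,x)$ be a point of the slab in question, and let $z_{n',i}$ be the vertex of one of the lenses concerned. Then $|t-t_{n',i}|\ge L\rho$. The form $(t,x)\mapsto x_1-\omega_1t$ vanishes at $(1,\omega)$, and at $(t,x)-z_{n',i}$ it equals $(1-\omega_1+o(1))(t-t_{n',i})$. So $(t,x)$ is at distance $\gtrsim L\rho$ from that cone, and \eqref{decay} applies.
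\end{proof}

\subsection{The phase inside a window}

\begin{lemma}\label{phase}
For each $n$ there is a function $\phi(t,y)$ on $I_n'\times\R^2$, with $|\p^j\phi|\lesssim B\rho^{1-j}$ for all $j$, which has the following properties.
\begin{itemize}
\item[(i)] The phase $\Psi=x_1-t-b_{n-1}-\phi$ satisfies
\[
\big|\Psi_t^2-|\nabla\Psi|^2+\Psi_t\{v_n,\Psi\}\big|\lesssim B^3+B|\Psi|/\rho .
\]
\item[(ii)] At the start of $I'_n$, $\phi$ is negligible. At the end of $I'_n$, $\lambda\phi(t_n,\delta Y)$ equals the left side of \eqref{taylor} up to a negligible error. At both times $|\p\phi|\lesssim B^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the coordinates
\[
(t',x_1',y')=\rho^{-1}(t-t_n+\Delta_0,\ x_1-t_n+\Delta_0-b_{n-1},\ y).
\]
Then $v_n=B\rho\,\psi_n(t',x')$, where $\psi_n$ is a combination of translates of $\psi$ along the hyperplane $x_1'=t'$. Let $\varphi_n$ be the same combination of translates of $\varphi$, so that $2\p_t\varphi_n=-\widetilde{\p_2\psi_n}$. We define
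\[
\phi=\rho\big(B\varphi_n+B^2\chi_n\big)(t',y'),\qquad\chi_n=\int_0^{t'}\mathcal E[\varphi_n,\psi_n] .
\]
The functions $\varphi_n$ and $\chi_n$ are bounded with all their derivatives, uniformly in $\lambda$. The translates are centred at the times $t'=(2i-1)L$, and the window is $0\le t'\le2i_0L$. Cross terms and tails are therefore negligible, which gives (ii).

The expression in (i) equals
\[
2\phi_t+\phi_t^2-|\nabla'\phi|^2+(1+\phi_t)(\p_2v_n+\p_1v_n\,\p_2\phi).
\]
Its $x_1$ derivative is $O(B/\rho)$, so it suffices to evaluate it where $\Psi=0$. There $x_1'=t'+B\varphi_n+O(B^2)$, and we expand in powers of $B$. The coefficient of $B$ is $2\p_t\varphi_n+\widetilde{\p_2\psi_n}=0$. The coefficient of $B^2$ is
\[
2\p_t\chi_n+(\p_t\varphi_n)^2-|\nabla'\varphi_n|^2+\p_t\varphi_n\,\widetilde{\p_2\psi_n}+\p_2\big(\varphi_n\widetilde{\p_1\psi_n}\big)=2\p_t\chi_n-2\mathcal E[\varphi_n,\psi_n]=0 .\qedhere
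\]
\end{proof}

\section{Proof that the solution follows the profile}\label{secT}

We now prove Proposition \ref{transfer}. On $I_n$ we define $\uP$ by \eqref{pulse}, with $b=b_n$ and $\tau=n+(t-t_n)/\ell$. On $I_n'$ we freeze the profile and use the phase of Lemma \ref{phase}:
\[
\uP=2\kappa\theta\lambda^{-1}(\p_X^{-1}W(n^-))(X,Y),\qquad X=\lambda\Psi,\quad Y=y/\delta .
\]
In both cases $\lambda^\sigma\|\p\uP\|_{L^2}+\|\p\uP\|_{H^\sigma}\lesssim1$, and $\uP$ is negligible outside the slab of Lemma \ref{guide}(iii). We set $u^a=v+\uP$.

\medskip\noindent\emph{The data.}
At $t=0$, all the cones $z_{n,i}+\mathcal C$ lie in $|x|\le2t_*+o(1)\le4c_2T_1+o(1)$. We take for $(u_0,u_1)$ the product of $u^a[0]$ with a cutoff equal to $1$ on $B(0,5c_2T_1)$ and supported in $B(0,6c_2T_1)$. This changes $u^a[0]$ by a negligible amount. We have $\delta^{-1}=o(\lambda)$ and $\mathcal N\lambda^\sigma=2c_1$, so the bound on the data follows from Lemma \ref{guide}(ii).

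Let $u$ be a solution as in the proposition. We apply \eqref{identity} with $G=1$ and with $v$ in place of $u^a$. By Lemma \ref{guide}(i) and (ii), it gives $\|\p(u-v)\|_{L^2}\lesssim\lambda^{-\sigma}$ on $[0,t_*]$. Hence $w=u-u^a$ satisfies the hypothesis of Lemma \ref{energy} on every interval, with $A$ independent of $\lambda$.

Below, $\Gamma'$ denotes $\Gamma$ without the contribution of $\|\p^2v\|_{L^\infty}$. That contribution adds up to $o(1)$ over $[0,t_*]$.

\medskip\noindent\emph{Free intervals.}
By Lemma \ref{guide}(iii), the interaction between $v$ and $\uP$ is negligible on $I_n$. So \eqref{parax} gives
\[
\int_{I_n}\|\mathcal L(u^a)\|_{L^2}dt\le2\mathcal N\int_n^{n+1}\big\|W_\tau+\tfrac12\p_X^{-1}\Delta_YW-\kappa q(W,W)\big\|_{L^2}d\tau+O(\mathcal N\theta^2).
\]
We choose the weight
\[
\gamma=\kappa\lambda\Big(\sup_{n<\tau<n+1,\ Y}|\p_XW|^2+\langle X\rangle^{-2}\Big),\qquad X=\lambda(x_1-t-b_n).
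\]
It is comparable to $\kappa\lambda\langle X\rangle^{-2}$, and $\int\gamma\le\kappa(\mathcal G^2+\pi)$. Moreover
\[
\p_t\p_2\uP=-2\kappa\ell^{-1}\big(\p_{Y_1}W+O(\theta^2)\big),\qquad\p_t\p_1\uP=-2\kappa\theta\lambda\big(\p_XW+O(\theta^2\langle X\rangle^{-1})\big).
\]
Since $\lambda\theta^2\ell=1$, these two terms contribute at most $2\kappa\mathcal G+5\kappa+o(\kappa)$ to $\Gamma$. The term $\gamma\,\p_2\uP$ contributes $O(\kappa^2)$. The term $\gamma\,\p_2v$ is negligible in the slab, and outside the slab it contributes $O(\ell\kappa\lambda(\lambda\rho)^{-2}B)=o(\kappa)$. Therefore
\[
\Gamma'\le C\kappa(1+\mathcal G^2)\quad\text{on }I_n,
\]
with an absolute constant $C$.

\medskip\noindent\emph{Windows.}
Up to negligible terms,
\[
\mathcal L(u^a)=\Box\uP+\{v_n,\p_t\uP\}+\{\uP,\p_tv_n\}+\{\uP,\p_t\uP\}.
\]
In the first two terms, the contributions in which both derivatives fall on the variable $X$ of the profile add up to
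\[
2\kappa\theta\lambda\,\p_XW\,\big(\Psi_t^2-|\nabla\Psi|^2+\Psi_t\{v_n,\Psi\}\big).
\]
We have $\lambda B^3=L^{d-1}B/\delta$. By Lemma \ref{phase}(i), this expression is at most $\kappa\theta L^{d}B/\delta$ times a rapidly decreasing function of $(X,Y)$.

The other terms which are linear in $\uP$ are at most $\kappa\theta B/\delta$ times such a function. Indeed $|\p\phi|+|\p v_n|\lesssim B$, $|\p^2\phi|+|\p^2v_n|\lesssim B/\rho$, and $\theta\le B$. In $\{\uP,\p_t\uP\}$ each product contains one derivative $\p_2$, which costs $\lambda B$ instead of $\lambda$. So this term has size $\kappa^2\theta B/\delta$. The window has length $\Delta_0\sim L^2\delta$, and \eqref{cond2} gives
\[
\int_{I_n'}\|\mathcal L(u^a)\|_{L^2}dt\lesssim\mathcal NL^{d+2}B=o(\kappa\mathcal N).
\]

Here we choose the weight
\[
\gamma=\frac{\kappa B^{1/2}}{B\rho}\Big\langle\frac{x_1-t-b_{n-1}}{B\rho}\Big\rangle^{-2}.
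\]
It is admissible because $B\rho\ge\lambda^{-1}$. Since $|\phi|\lesssim B\rho$, we have $\gamma^{-1}\lesssim\kappa^{-1}B^{1/2}\rho\,\langle X\rangle^2$. We also have
\[
|\p_t\p_2\uP|\lesssim\kappa B/\delta,\qquad|\p_2u^a|\lesssim B,\qquad|\p_t\p_1\uP|\lesssim\kappa\delta^{-1}\langle X\rangle^{-1}.
\]
It follows that
\[
\Gamma'\lesssim\kappa\big(B^{1/2}+BL^2+B^{1/2}L+B^{1/2}L^3\big)=o(\kappa)\quad\text{on }I_n'.
\]

\medskip\noindent\emph{Junctions.}
At the ends of a window, on both sides, we have $\p_t\uP=-\p_1\uP+O(\mathcal NB^2)$ and $\nabla'\uP=O(\mathcal NB^2)$ in $L^2$. This follows from Lemma \ref{phase}(ii) and $\theta\le B^2$. At the start of $I'_n$ the jump of $\p_1\uP$ is negligible. At the end, Lemma \ref{phase}(ii) and \eqref{taylor} bound it in $L^2$ by
\[
\mathcal N\|W(n^+)-\sT_{\Phi_n}W(n^-)\|_{L^2}+O(\mathcal N\lambda^{-1}).
\]
So the two jumps of $\p w$ add up to at most $2\mathcal N\|W(n^+)-\sT_{\Phi_n}W(n^-)\|_{L^2}+o(\kappa\mathcal N)$.

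\medskip\noindent\emph{Conclusion.}
There are at most $T_1/\kappa$ intervals of each kind, and $\p w(0)$ is negligible. Applying Lemma \ref{energy} on each interval in turn, we obtain
\[
\|\p w(t_*)\|_{L^2}\le\mathcal N\Big(C_0e^{C_0T_1(1+\mathcal G^2)}\mathcal D+o(1)\Big).
\]
We now restrict $\p_1(u-v)=\p_1\uP+\p_1w$ to the frequencies $|\xi_1|\ge\lambda k_0$. This gives
\[
\|(u-v)(t_*)\|_{H^s}\ge(\lambda k_0)^\sigma\Big(\mathcal N\|\one_{|k|\ge k_0}W(N^-)\|_{L^2}-\|\p w(t_*)\|_{L^2}\Big).
\]
Since $\|v(t_*)\|_{H^s}=o(1)$, Proposition \ref{transfer} is proved. \qed

\section{Growth of the profile}\label{secG}

In this section we prove Proposition \ref{growth}. The profile is the sum of a pump $P$ and a small wave $Z$ of high frequency. We choose the polynomials so that, on average, $P$ does not act on itself but compresses $Z$ at a constant rate.

\subsection{A cell which reverses the sign}

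Let $\Phi_*=\frac12(Y_1^2+3Y_2^2)$ and $\sC=\sT_{\Phi_*}\sD_1$. For $j\le\tau<j+1$ and $0\le j\le5$, we put $S(\tau)=\sD_{\tau-j}\sC^j$.

\begin{lemma}\label{cell}
We have $\sC^6=-I$.
\end{lemma}

\begin{proof}
A dilation in $Y$ reduces any $k>0$ to $k=1$, and the case $k<0$ follows by conjugation. At $k=1$, $\sC$ is the tensor product of the one-dimensional operators $e^{-iaY^2/2}e^{i\p_Y^2/2}$ with $a=1$ and $a=3$. Write $a=2-2\cos\vartheta$, so that $\vartheta=\pi/3$ or $\vartheta=2\pi/3$.

Conjugation by such an operator acts on the span of $Y$ and $-i\p_Y$ by a matrix of determinant $1$ and trace $2\cos\vartheta$. Hence its sixth power commutes with $Y$ and $\p_Y$, and is a scalar. The Gaussian $\exp\big(\frac i2(e^{i\vartheta}-1)Y^2\big)$ is an eigenfunction with eigenvalue $e^{-i\vartheta/2}$. So $\sC$ has the eigenvalue $e^{-i\pi/2}$, whose sixth power is $-1$.
\end{proof}

The nonlinear effect of one cell is the bilinear map with values in $L^2$ given by
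\[
\sQ(F,F')=\int_0^6S(\tau)^{-1}q\big(S(\tau)F,S(\tau)F'\big)\,d\tau .
\]
We write $\sQ_\Phi(F)=\sT_\Phi^{-1}\sQ(\sT_\Phi F,\sT_\Phi F)$. We will also use the seminorm
\[
[F]=\sup_{0\le\tau<6}\|\p_{Y_1}S(\tau)F\|_{L^\infty}+\Big\|\sup_{0\le\tau<6,\ Y}|\p_XS(\tau)F|\Big\|_{L^2_X}
\]
and the scaling $F_K(X,Y)=K^{-1/2}F(KX,K^{1/2}Y)$. This scaling commutes with $S(\tau)$, and
\begin{equation}\label{scale}
\|F_K\|_{L^2}=K^{-3/2}\|F\|_{L^2},\qquad[F_K]=[F],\qquad\sQ(F_K,F_K)=\sQ(F,F)_K .
\end{equation}

\subsection{The pump}

\begin{lemma}\label{pump}
There is $P\in\Ss$ with spectrum in $9/10\le|k|\le11/10$, odd in $Y_1$ and even in $Y_2$, whose support in $Y$ is a compact subset of $\R^2\setminus0$, and such that the function $\Theta(\tau)=\p_X^{-1}S(\tau)P$ satisfies
\[
\int_0^6\p_{Y_1}\Theta(\tau,0,0)\,d\tau=0,\qquad\int_0^6\p_X\p_{Y_1}\Theta(\tau,0,0)\,d\tau=1 .
\]
\end{lemma}

\begin{proof}
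For a function $\chi(Y)$, let $\Lambda_k\chi=\int_0^6\p_{Y_1}(S(\tau)\chi)(0)\,d\tau$, where $S(\tau)$ acts at frequency $k$. For $k=1$ we have
\[
\Lambda_1=\Lambda^0\sum_{j=0}^5\sC^j,\qquad\Lambda^0\chi=\frac1{(2\pi)^2}\int\frac{2\eta_1(1-e^{-i|\eta|^2/2})}{|\eta|^2}\,\widehat\chi(\eta)\,d\eta .
\]
The symbol is $O(\langle\eta\rangle^{-1})$. So $\Lambda^0$ is a nonzero continuous functional on $\Sigma=\{\chi\in H^1(\R^2):|Y|\chi\in L^2\}$. The operator $\sC$ is bounded on $\Sigma$, and $\sum_j\sC^j$ is onto, because $(\sum_j\sC^j)(I-\sC)=2I$ by Lemma \ref{cell}. Hence $\Lambda_1$ is continuous and nonzero on $\Sigma$.

A point has zero $H^1$ capacity in the plane, so $C_c^\infty(\R^2\setminus0)$ is dense in $\Sigma$. We can thus find a real $\chi\in C_c^\infty(\R^2\setminus0)$ with $\Lambda_1\chi\ne0$. By symmetry we may take it odd in $Y_1$ and even in $Y_2$. By continuity, $\Lambda_k\chi\neq0$ for $k$ near $1$.

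For $P=a(X)\chi(Y)$, the function $X\mapsto\int_0^6\p_{Y_1}\Theta(\tau,X,0)d\tau$ has Fourier transform $(ik)^{-1}\widehat a(k)\Lambda_k\chi$. It can therefore be any real Schwartz function with spectrum close enough to $\pm1$. We choose one which is odd and has derivative $1$ at the origin.
\end{proof}

We now compute the action of $P$ on a wave of high frequency concentrated at the origin. Let
\[
\mathcal Z=X\p_X+\tfrac12Y\cdot\nabla_Y+1,\qquad\text{so that}\quad e^{t\mathcal Z}F=e^tF(e^tX,e^{t/2}Y).
\]
Let $\mathfrak g$ be the real Lie algebra spanned by the operators $Y_j^2\p_X$, $Y_j\p_{Y_j}+\frac12$ and $\p_X^{-1}\p_{Y_j}^2$, $j=1,2$. At each frequency $k$, its elements are $i$ times real quadratic Hamiltonians. They generate unitary groups which preserve $\Ss$ and the spectrum (see \cite[Chapter 4]{F}). The operators $\p_X$ and $\mathcal Z$ commute with $S(\tau)$, and $\mathcal Z$ commutes with $\mathfrak g$. Conjugation by $S(\tau)$ preserves $\mathfrak g$.

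\begin{lemma}\label{linear}
There is $\mathsf A\in\mathfrak g$ such that, uniformly for $F$ in a bounded subset of $\Ss$ and $K\ge1$,
\[
\big\|\sQ(P,F_K)+\sQ(F_K,P)-\big((\mathcal Z-1+\mathsf A)F\big)_K\big\|_{L^2}\lesssim K^{-5/2}.
\]
\end{lemma}

\begin{proof}
Let $H=S(\tau)F$. The function $q(\Theta_X,H_K)+q(H_K,\Theta_X)$ is the image under the scaling $(\cdot)_K$ of
\[
K\Theta_{Y_1}H_X-K^{1/2}\Theta_XH_{Y_1}+K^{-1/2}\Theta_{XX}\,\p_X^{-1}H_{Y_1}-\Theta_{XY_1}H,
\]
where $\Theta$ and its derivatives are evaluated at $(\tau,X/K,Y/K^{1/2})$. The function $\Theta$ is odd in $Y_1$ and even in $Y_2$. By Taylor's formula, the last expression equals
\[
\Big(Ka_0\,\p_X+a_1\,(X\p_X-Y_1\p_{Y_1}-1)+(a_2Y_1^2+a_3Y_2^2)\,\p_X\Big)H+O_{L^2}(K^{-1}).
\]
Here the $a_j$ are bounded real functions of $\tau$, with $a_0=\Theta_{Y_1}(\tau,0,0)$ and $a_1=\Theta_{XY_1}(\tau,0,0)$. Next,
\[
X\p_X-Y_1\p_{Y_1}-\mathcal Z=-\tfrac32\big(Y_1\p_{Y_1}+\tfrac12\big)-\tfrac12\big(Y_2\p_{Y_2}+\tfrac12\big)\in\mathfrak g .
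\]
We apply $S(\tau)^{-1}$ and integrate in $\tau$. Lemma \ref{pump} gives $\int a_0=0$ and $\int a_1=1$, and the result follows from \eqref{scale}.
\end{proof}

\subsection{Removing the self-interaction of the pump}

Fix an open disc $\mathcal O$ centred at $Y=0$ whose closure does not meet the support of $P$. Fix $\zeta\in C_c^\infty(\mathcal O)$ equal to $1$ near $0$. Let $\mu(h)$ be a real even Schwartz function with $\|\mu\|_{L^1}=2$, such that $\widehat\mu$ is supported in $4/5\le|k|\le6/5$ and equals a constant $c>0$ on $9/10\le|k|\le11/10$. Since $\int\mu=0$, the positive and negative parts $\mu_\pm$ are probability densities. We consider
\[
\overline\sQ(F)=\int\mu(h)\,\sQ_{h\one_{\mathcal O}}(F)\,dh .
\]

Given $R$, define $T$ by $e^{(\sigma-1)cT}=20R$. Take $F^0\in\Ss$ with $\|F^0\|_{L^2}=1$ and spectrum in $1\le|k|\le2$. For $0\le\st\le T$ we set
\[
F(\st)=e^{c\st(\mathcal Z-1)}e^{c\st\mathsf A}F^0,\qquad Z(\st)=\eta\,\zeta(Y)\,F(\st)_K,\qquad V(\st)=P+Z(\st),\qquad\mathsf n=\eta K^{-3/2}.
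\]
Here $\eta$ is small and $K$ is large. The function $F(\st)$ has norm $e^{-c\st}$ in $L^2$, and its spectrum lies in $e^{c\st}\le|k|\le2e^{c\st}$. Note that $Z=\eta\big(\zeta(Y/K^{1/2})F\big)_K$, and that $\zeta(Y/K^{1/2})F-F=O(K^{-1})$ in the Schwartz space.

\begin{lemma}\label{averaged}
For $K$ large, and with $C$ independent of $\eta$ and $K$, we have on $[0,T]$
\[
\|\p_{\st}V-\overline\sQ(V)\|_{L^2}\le C\mathsf n(\eta+K^{-1}),\qquad\sup_h\,[\sT_{h\one_{\mathcal O}}V]\le[P]+C\eta .
\]
\end{lemma}

\begin{proof}
Write $H^h(X,Y)=H(X-h,Y)$. Then
\[
\sT_{h\one_{\mathcal O}}V=P+Z^h,\qquad\sT_{h\one_{\mathcal O}}^{-1}H=\one_{\mathcal O^c}H+\one_{\mathcal O}H^{-h}.
\]
The second bound of the lemma follows from \eqref{scale}. For the first, we expand $\overline\sQ(V)$ into three parts.

The part quadratic in $P$ is
\[
\one_{\mathcal O^c}\,\sQ(P,P)\int\mu+\one_{\mathcal O}\,\big(\mu*_X\sQ(P,P)\big).
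\]
It vanishes. Indeed $\int\mu=0$, and the spectrum of $\sQ(P,P)$ lies in $\{|k|\le1/5\}\cup\{9/5\le|k|\le11/5\}$, where $\widehat\mu=0$.

The part quadratic in $Z$ is $O(\eta^2K^{-3/2})=O(\eta\mathsf n)$ in $L^2$, by \eqref{scale}.

For the mixed part, let $\sQ'(H,H')=\sQ(H,H')+\sQ(H',H)$. Since $\sQ$ commutes with translations in $X$, this part equals
\[
\one_{\mathcal O^c}\,\sQ'(P,\mu*_XZ)+\one_{\mathcal O}\,\sQ'(\mu*_XP,Z)=c\,\one_{\mathcal O}\,\sQ'(P,Z).
\]
We used that $\mu*_XP=cP$, and that $\mu*_XZ=0$ for $K\ge2$. By Lemma \ref{linear}, the right side is
\[
c\eta\,\one_{\mathcal O}\big((\mathcal Z-1+\mathsf A)F\big)_K+O(\mathsf nK^{-1})=\p_\st Z+O(\mathsf nK^{-1}).\qedhere
\]
\end{proof}

We now fix the parameters. Put
\[
T_1=12T,\qquad\mathcal G_0=[P]+3,\qquad \epsilon_0=\frac{\mathsf n\,e^{-cT}}{4C_0e^{C_0T_1(1+\mathcal G_0^2)}}.
\]
The ratio $\epsilon_0/\mathsf n$ does not depend on $\eta$ or $K$. We choose $\eta$ small, and then $K$ large, so that the two right sides in Lemma \ref{averaged} are at most $\epsilon_0/(4T)$ and $[P]+1$. Since $\mathsf nK^\sigma=\eta K^{\sigma-3/2}\to\infty$ and $2^\sigma<4$, we can also arrange that
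\begin{equation}\label{ends}
\|V(0)\|_{\dot H^\sigma_X}\le\mathsf m:=5\mathsf nK^\sigma,\qquad\|\one_{|k|\ge k_0}V(T)\|_{L^2}\ge\tfrac34\mathsf ne^{-cT},\quad\text{where }k_0=Ke^{cT}.
\end{equation}

Next we pass to finitely many polynomials. The map $h\mapsto\sQ_{h\one_{\mathcal O}}(V)$ is bounded and continuous with values in $C([0,T];L^2)$. Its integrals against $\mu_+$ and $\mu_-$ can therefore be approximated by averages over $J$ values of $h$, for $J$ large.

For each of these values, the Weierstrass theorem gives polynomials which converge to $h\one_{\mathcal O}$ almost everywhere, and in $C^\infty$ near the compact $Y$-supports of $P$ and $\zeta$. Along such a sequence, $\sT_\Phi V\to\sT_{h\one_{\mathcal O}}V$ in the Schwartz space, uniformly in $\st$ and with spectra in a fixed compact subset of $\R\setminus0$. Also $\sT_\Phi^{-1}\to\sT_{h\one_{\mathcal O}}^{-1}$ strongly on $L^2$. Hence there are polynomials $\Phi^0,\dots,\Phi^{2J-1}$ such that, on $[0,T]$,
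\begin{equation}\label{disc}
\Big\|\p_\st V-\frac1J\sum_{j=0}^{2J-1}(-1)^j\sQ_{\Phi^j}(V)\Big\|_{L^2}\le\frac{\epsilon_0}{2T},\qquad[\sT_{\Phi^j}V]\le[P]+2 .
\end{equation}

\subsection{Construction of the guided profile}

Let $\mathsf R(\tau)$ be the $12J$-periodic family of unitary operators given by
\[
\mathsf R(6j+\tau)=(-1)^jS(\tau)\sT_{\Phi^j},\qquad0\le\tau<6,\quad0\le j<2J .
\]
Between integer times, $\mathsf R(\tau)$ evolves by $\sD_\tau$. By Lemma \ref{cell}, at each integer $n$ we have $\mathsf R(n^+)=\sT_{\Phi_n}\mathsf R(n^-)$. Here $\Phi_n=\Phi_*$ inside a cell, and $\Phi_n=\Phi_*+\Phi^{j+1}-\Phi^j$ between two cells, with $\Phi^{2J}=\Phi^0$. These polynomials form our finite set $\mathcal F$. For $H\in\Ss$,
\begin{equation}\label{period}
\int_0^{12J}\mathsf R^{-1}q(\mathsf RH,\mathsf RH)\,d\tau=\sum_{j=0}^{2J-1}(-1)^j\sQ_{\Phi^j}(H).
\end{equation}

The functions $q(\mathsf R(\tau)V(\st),\mathsf R(\tau)V(\st))$ form a relatively compact subset of $L^2$. So there is a Fourier multiplier $\Pi$ in $X$, with real even symbol in $C_c^\infty(\R\setminus0)$, such that $I-\Pi$ maps all of them to functions of norm at most $\epsilon_0/(8T_1)$.

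Let $N=12J\lfloor T/(\kappa J)\rfloor$, which is at most $T_1/\kappa$, and let $V_i=V(\kappa Ji)$. For $12Ji\le\tau<12J(i+1)$ we define
\[
W(\tau)=\mathsf R(\tau)\Big(V_i+\kappa\int_{12Ji}^\tau\mathsf R^{-1}\,\Pi\,q(\mathsf RV_i,\mathsf RV_i)\,d\tau'\Big).
\]
This is a guided profile for a set $\mathcal K$ independent of $\kappa$, and $W=\mathsf RV_i+O(\kappa)$ in $\Ss$. By \eqref{disc}, $\mathcal G\le[P]+2+O(\kappa)\le\mathcal G_0$.

We estimate the defect. Between integer times,
\[
W_\tau+\tfrac12\p_X^{-1}\Delta_YW-\kappa q(W,W)=-\kappa(I-\Pi)q(\mathsf RV_i,\mathsf RV_i)+O(\kappa^2).
\]
This contributes at most $\epsilon_0/8+O(\kappa)$ to $\mathcal D$. The jump $W(n^+)-\sT_{\Phi_n}W(n^-)$ vanishes unless $n$ is a multiple of $12J$. At such a time, \eqref{disc} and \eqref{period} bound its norm by
\[
\kappa J\,\frac{\epsilon_0}{2T}+12\kappa J\,\frac{\epsilon_0}{8T_1}+O(\kappa^2).
\]
There are at most $T/(\kappa J)$ such times. Therefore $\mathcal D\le\frac34\epsilon_0+O(\kappa)\le\epsilon_0$.

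Finally, $W(0^+)=\sT_{\Phi^0}V(0)$ and $W(N^-)=\mathsf R(N^-)V(T)+O(\kappa)$ in $L^2$. These operators are unitary and commute with $\p_X$. So \eqref{ends} gives $\|W(0^+)\|_{\dot H^\sigma_X}\le\mathsf m$ and, for small $\kappa$,
\[
k_0^\sigma\Big(\|\one_{|k|\ge k_0}W(N^-)\|_{L^2}-C_0e^{C_0T_1(1+\mathcal G^2)}\mathcal D\Big)\ge\tfrac14k_0^\sigma\,\mathsf ne^{-cT}=\frac{e^{(\sigma-1)cT}}{20}\,\mathsf m=R\,\mathsf m .
\]
Proposition \ref{growth} is proved. \qed

\section{Norm inflation, and a gluing argument to construct the data}\label{secF}

\begin{proof}[Proof of Theorem \ref{main1}]
We apply Proposition \ref{growth} with $R=10\varepsilon^{-2}$. Then we apply Proposition \ref{transfer} with
\[
c_1=\frac{\varepsilon}{5\mathsf m},\qquad c_2=\frac{\varepsilon}{6T_1},\qquad M=\frac1\varepsilon .
\]
The data are supported in $B(0,\varepsilon)$, their norm is at most $4\varepsilon/5+o(1)$, and $t_*\le\varepsilon$. A solution bounded by $1/\varepsilon$ would satisfy $\|u[t_*]\|_{\Hs}\ge2c_1R\mathsf m-o(1)=4/\varepsilon-o(1)$. For large $\lambda$ this is a contradiction.
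\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A solution in $\Hs$ satisfies
\[
\p_t\big(\tfrac12|\p u|^2\big)=\operatorname{div}(u_t\nabla u)-\tfrac12\{u,u_t^2\}.
\]
The flux is bounded by $1+\|\nabla u\|_{L^\infty}$ times the energy density. Hence the support of $u$ spreads at speed at most $1+\|\nabla u\|_{L^\infty}$.

Choose disjoint balls $B(a_j,4r_j)$, with $r_j\le1$, which shrink to the origin. Let $\chi_j$ be a cutoff equal to $1$ on $B(a_j,2r_j)$ and supported in $B(a_j,3r_j)$. Let $C_j$ be the norm of multiplication by $\chi_j$ on $\Hs$. Given $\varepsilon\in(0,1)$, put
\[
\varepsilon_j=\min\Big(2^{-j}\varepsilon,\ \frac{r_j}j,\ \frac1{jC_j}\Big).
\]
Take the data of Theorem \ref{main1} for $\varepsilon_j$, translate them to $a_j$, and sum over $j\ge1$. The sum is compactly supported, smooth away from the origin, and of norm at most $\varepsilon$ in $\Hs$.

Suppose that a solution $u$ exists on $[0,T]$, with $\sup_t\|u[t]\|_{\Hs}=M<\infty$. Then $\|\nabla u\|_{L^\infty}\le CM$. For $j$ large we have $\varepsilon_j\le T$ and $(1+CM)\varepsilon_j<r_j/2$. So $u$ vanishes on $\frac32r_j\le|x-a_j|\le\frac72r_j$ for $0\le t\le\varepsilon_j$. It follows that $\chi_ju$ solves \eqref{model} on $[0,\varepsilon_j]$ with the $j$-th data. Its norm is at most $C_jM$, which is at most $1/\varepsilon_j$ once $j\ge M$. This contradicts Theorem \ref{main1}.
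\end{proof}

\end{document}
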